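# The sharp almost everywhere bound for the discrepancy of dilated integer sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(n_k)$ be a strictly increasing sequence of positive integers, and let $D_N(x)$ be the discrepancy of $n_1x,\dots,n_Nx$ modulo one. R. C. Baker proved in 1981 that $ND_N(x)\ll\sqrt N(\log N)^{3/2+\varepsilon}$ for almost all $x$. We prove that
$$ND_N(x)\ll\sqrt{N\log N}\,(\log\log N)^{3/2+\varepsilon}\quad\text{for almost all }x,$$
and that this can fail for $\varepsilon=0$. More precisely, we give an integral test describing all bounds that hold for every sequence.

## 1. Introduction

For a finite set $A\subset\mathbb Z$ put
$$\Delta_A(x)=\sup_{0\le a<b\le1}\big|\#\{n\in A:\{nx\}\in[a,b)\}-(b-a)|A|\big|.$$
Given positive integers $n_1<n_2<\cdots$, write $\Delta_N=\Delta_{\{n_1,\dots,n_N\}}=ND_N$. Let $\psi(t)=\{t\}-\frac12$ and $e(t)=e^{2\pi it}$, and let $\mathbb P$ be Lebesgue measure on $\mathbb T=\mathbb R/\mathbb Z$.

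### Previous results

Weyl proved in 1916 that $\Delta_N(x)=o(N)$ almost everywhere. Erdős and Koksma [EK] and Cassels [Ca] obtained the bound $\sqrt N(\log N)^{5/2+\varepsilon}$. To my knowledge, the best previous upper bound is Baker's [Ba]:
$$\Delta_N(x)\ll\sqrt N(\log N)^{3/2+\varepsilon}\quad\text{a.e.}$$

The best previous lower bound comes from the work of Berkes and Philipp [BP] on exponential sums. For sufficiently regular nondecreasing $\phi$, they showed that $\sum_{k\le N}e(n_kx)\ll\sqrt N\phi(N)$ holds a.e. for every sequence if and only if $\sum 1/(N\phi(N)^2)<\infty$. So the optimal exponent of $\log N$ in Baker's theorem lies between $1/2$ and $3/2$. The survey [ABT, §2] calls its determination "one of the most fundamental problems in metric discrepancy theory".

More was known for a single periodic function $f$ of bounded variation and mean zero. Improving on Aistleitner, Berkes and Seip [ABS], Lewko and Radziwiłł [LR] proved
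$$\sum_{k\le N}f(n_kx)\ll\sqrt{N\log N}\,(\log\log N)^{3/2+\varepsilon}\quad\text{a.e.}\tag{1}$$
They record the conjecture that the optimal exponent of $\log\log N$ is $1/2$. The bound (1) does not control the discrepancy, because the extremal interval depends on $x$ and $N$.

### New results

**Theorem 1.** *Let $\phi:\mathbb N\to(0,\infty)$ be nondecreasing, and consider the series*
$$\sum_{N\ge3}\frac{(\log\log N)^2}{N\phi(N)^2}.\tag{2}$$

*(a) If (2) converges, then every strictly increasing sequence of positive integers satisfies $\Delta_N(x)=o(\sqrt N\phi(N))$ for almost all $x$.*

*(b) If (2) diverges, then there is such a sequence with*
$$\limsup_{N\to\infty}\frac{\Delta_N(x)}{\sqrt N\phi(N)}=\limsup_{N\to\infty}\frac{|\sum_{k\le N}\psi(n_kx)|}{\sqrt N\phi(N)}=\infty\quad\text{for almost all }x.$$

Thus the optimal exponent in Baker's theorem is $1/2$. Part (b) also shows that the exponent $3/2$ in (1) is optimal, which disproves the conjecture recorded in [LR].

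Part (a) follows from a maximal inequality.

**Theorem 2.** *For $N\ge16$, positive integers $n_1<\dots<n_N$ and $\lambda>0$,*
$$\mathbb P\Big(\max_{M\le N}\Delta_M>\lambda\sqrt N\Big)\ll\frac{(\log\log N)^2}{\lambda^2}+\frac{(\log\log N)^8}{\lambda^4}.$$
*Moreover, $\|\max_{M\le N}\Delta_M\|_2\ll\sqrt N(\log\log N)^2$. The implied constants are absolute.*

Baker's argument gives $\sqrt N\log N$ for this $L^2$ norm.

### Method

Our starting point is the idea behind the sharp threshold theorem of Aistleitner, Frühwirth and Prochno [AFP], which builds on the martingale method of Berkes and of Philipp and Stout. The tails of a sum of dilates are governed by a conditional variance, whose Fourier coefficients count solutions of two-term equations $hn-h'n'=c$. Upper bounds follow from controlling this variance. Counterexamples come from making it large on a small set.

We use both halves of this idea, without a gap condition. Consider a block of harmonics
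$$G(x,a)=\frac1H\sum_{H<h\le2H}w_h\sum_{n\in A}e(h(nx-a)),$$
where $a$ is an endpoint of the test interval. We condition on $Qx \bmod 1$ instead of on dyadic intervals. The conditional second moment of $G(x,a)$ is
$$\frac1{H^2}\sum_{h,h'}w_h\overline{w_{h'}}\,e((h'-h)a)\sum_{c\in Q\mathbb Z}\#\{(n,n')\in A^2:hn-h'n'=c\}\,e(cx).$$
Lemma 6 shows that, for suitable $A$, this is small at every *predictable* endpoint, meaning one determined by $Qx\bmod 1$. In [AFP] the corresponding control comes from a Diophantine hypothesis. Here it comes from a new operator estimate, Lemma 3. We then decompose an arbitrary set $A$ so that the relevant endpoints are predictable, up to a multiple of $1/p$ for a prime $p$.

For the lower bound we make the conditional variance large on a union of small Bohr sets, indexed by a set of Gál's type [Ga].

Some further ideas are borrowed. Splitting the harmonics by their largest prime factor follows [LR]. Extracting a prime factor of $h$ is in the spirit of Montgomery and Vaughan [MV]. Comparing large Fourier coefficients at $x$ and at $px$ was suggested by the work of Matomäki, Radziwiłł and Tao [MRT].

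Besides textbook facts, we use two results.

* **Carleson–Hunt inequality** [Hu]. If $n_1<\dots<n_N$, then $\big\|\max_{M\le N}|\sum_{k\le M}e(n_kx)|\big\|_2\ll\sqrt N$.
* **Vaaler's approximation** [Va]. For each $N$ there are complex numbers $\gamma_h$ with $|\gamma_h|\le1$ such that, for all real $t$,
$$\Big|\psi(t)-\operatorname{Re}\sum_{h=1}^N\frac{\gamma_h}he(ht)\Big|\le\frac1{2N+2}\sum_{|h|\le N}\Big(1-\frac{|h|}{N+1}\Big)e(ht).\tag{3}$$

### Notation

In Sections 2–5, and in the proof of Theorem 2, $N$ is a sufficiently large power of $2$, implied constants are absolute, and
$$L=\lceil\log N\rceil,\qquad\delta=L^{-600},\qquad z=L^{10^6}.$$
These exponents are not optimized. For finite $B\subset\mathbb Z$ put $f_B(x)=\sum_{n\in B}e(nx)$.

A function $\mu:\{1,\dots,N\}\to[0,\infty)$ is called **diffuse** if
$$\sum_h\mu(h)\le1\qquad\text{and}\qquad\sum_{h\mid T}\mu(h)\le\frac{\log|T|}{z}\quad\text{for every integer }T\ne0.$$

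## 2. Averages of dilations

To make dilations invertible, we work on the compact group $X$ dual to the discrete group $\mathbb Q$, with Haar probability measure. Its characters $e_d$, $d\in\mathbb Q$, are orthonormal.

Each positive rational $s$ induces a measure-preserving automorphism of $X$. Let $U_s$ be composition with this automorphism, so that $U_se_d=e_{sd}$. The $U_s$ commute and are isometries of every $L^q(X)$.

Functions on $\mathbb T$ lift to $X$ through the map dual to $\mathbb Z\subset\mathbb Q$. The lift preserves distributions, and sends $e(nx)$ to $e_n$ and $g(hx)$ to $U_hg$.

**Lemma 3.** *Let $\mu$ be diffuse and let $\mathcal A=\sum_h\mu(h)U_h$. There is a linear operator $\mathcal R$ on $L^2(X)$ with $\|\mathcal R\|\le1$ and $\|\mathcal A^*-\mathcal R\|\le\delta^2$, such that*
$$\Big|\int_Xe_d\,\mathcal R\xi\,\overline{\mathcal R\xi'}\Big|\le N^{-10}\|\xi\|_\infty\|\xi'\|_\infty\tag{4}$$
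*for all bounded $\xi,\xi'$ and all rational $d\ne0$.*

*Proof.* Put $J=L^{3000}$, $\ell=2J^{12}$ and $m=L\ell$. Then $3m^5\le z$. We first prove that, for bounded $\tau$ and $d\neq0$,
$$\Big|\int e_d\,|(\mathcal A^*)^L\tau|^2\Big|\le2m^{-L/4}\|\tau\|_2^{2-2/\ell}\|\tau\|_\infty^{2/\ell}.\tag{5}$$

**Step 1: a high power.** For $|\zeta|=1$, let $\mathcal M=\mathcal A^L\operatorname{Re}(\zeta e_d)(\mathcal A^*)^L$, where the middle factor acts by multiplication. For a suitable $\zeta$, the left side of (5) equals $\langle\mathcal M\tau,\tau\rangle$. Since $\mathcal M$ is self-adjoint and $\ell$ is even, the spectral theorem and Jensen's inequality give
$$|\langle\mathcal M\tau,\tau\rangle|^\ell\le\|\tau\|_2^{2\ell-2}\langle\mathcal M^\ell\tau,\tau\rangle.$$
So it suffices to prove
$$\langle\mathcal M^\ell\tau,\tau\rangle\le2m^{-m/4}\|\tau\|_\infty^2.\tag{6}$$

Expand $\mathcal M^\ell$ into ordered products $\prod_{j=1}^\ell U_{u_j}e_{\epsilon_jd}U_{v_j}^{-1}$. Here $\epsilon_j=\pm1$, and each $u_j$ and each $v_j$ is a product of $L$ integers weighted by $\mu$. The weights of the choices of $(\epsilon_j,v_j)_{j\le\ell}$ have total absolute value at most $1$. It therefore suffices to prove the bound in (6) for each fixed such choice.

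The remaining variable is a tuple $\mathbf h=(h_1,\dots,h_m)$, with weight $\prod_s\mu(h_s)$. Its positions form $\ell$ consecutive blocks of length $L$, and $u_j$ is the product over block $j$. Put $v=v_1\cdots v_\ell$ and $c_j=\epsilon_jv_j\cdots v_\ell$. Moving all dilations to the right gives
$$\prod_{j=1}^\ell U_{u_j}e_{\epsilon_jd}U_{v_j}^{-1}=e_{dT(\mathbf h)/v}\,U_{h_1\cdots h_m/v},\qquad T(\mathbf h)=\sum_{j=1}^\ell c_ju_1\cdots u_j.\tag{7}$$
Permuting $\mathbf h$ does not change the dilation. We show that it usually produces many different characters.

**Step 2: accidental divisibility is rare.** For $1\le j<i\le\ell+1$ define the integer
$$T_{j,i}=\sum_{t=j}^{i-1}c_tu_j\cdots u_t.$$
It depends only on the blocks before block $i$, and $|T_{j,i}|\le\ell N^{2m}$. Call a position $s$ in block $i$

* *ambiguous* if $h_s\mid T_{j,i}$ for some $j<i$;
* *accidental* if $h_s\mid T_{j,i}$ for some $j<i$ with $T_{j,i}\ne0$.

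If $T_{j,i}=0$, then $i\ge j+2$ and $T_{j,i-1}=-c_{i-1}u_j\cdots u_{i-1}$ is a nonzero multiple of $u_{i-1}$. In that case every position in block $i-1$ is accidental. Hence there are at most twice as many ambiguous positions as accidental ones.

Given the earlier blocks, diffuseness shows that the values making a given position accidental have $\mu$-mass at most
$$\ell\log(\ell N^{2m})/z\le3m^2/z\le m^{-3}.$$
Summing over the blocks from last to first, we see that the tuples in which all positions of a given set $I$ are accidental have weight at most $m^{-3|I|}$.

Call $\mathbf h$ *good* if it has at most $m/4$ ambiguous positions. Any other tuple has more than $m/8$ accidental positions. So the tuples that are not good have total weight at most $2^mm^{-3m/8}\le m^{-m/4}$. They contribute at most $m^{-m/4}\|\tau\|_\infty^2$ to (6).

**Step 3: recovering the order.** Fix any tuple $\mathbf h$ and any integer $T$. We count the permutations $\pi\in S_m$ for which $\mathbf h^\pi=(h_{\pi(s)})_s$ is good and $T(\mathbf h^\pi)=T$. Call $\pi(s)$ the label at position $s$.

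First specify the ambiguous positions of $\mathbf h^\pi$ and their labels. There are at most $2^mm^{m/4}$ choices. We claim that these data determine the set of labels in every block.

For the tuple $\mathbf h^\pi$, write $T_j=T_{j,\ell+1}$ and $T_{\ell+1}=0$. Then
$$T_1=T,\qquad T_j=u_j(c_j+T_{j+1}),\qquad T_j\equiv T_{j,i}\pmod{u_i}\quad(j<i\le\ell).$$
Suppose that $T_j$ and the label sets of the blocks before $j$ are known. Let $t$ be a label that is neither in those blocks nor at an ambiguous position. If $t$ lies in block $j$, then $h_t\mid T_j$. If it lies in a block $i>j$, then $h_t\nmid T_{j,i}$, and so $h_t\nmid T_j$. This determines the label set of block $j$, hence $u_j$, and hence $T_{j+1}$. The claim follows by induction.

There are $(L!)^\ell\le L^m$ ways to order the labels within the blocks. So the proportion of permutations counted is at most
$$\frac{2^mm^{m/4}L^m}{m!}\le(6Lm^{-3/4})^m\le m^{-m/2}.$$
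It follows that
$$\Psi_{\mathbf h}=\frac1{m!}\sum_{\pi:\ \mathbf h^\pi\text{ good}}e_{dT(\mathbf h^\pi)/v}$$
has nonnegative Fourier coefficients, each at most $m^{-m/2}$, with sum at most $1$. Thus $\|\Psi_{\mathbf h}\|_1\le\|\Psi_{\mathbf h}\|_2\le m^{-m/4}$.

Both the weight of $\mathbf h$ and the dilation in (7) are invariant under permutations. Hence the good tuples contribute
$$\sum_{\mathbf h}\Big(\prod_s\mu(h_s)\Big)\langle\Psi_{\mathbf h}U_{h_1\cdots h_m/v}\tau,\tau\rangle,$$
which has absolute value at most $m^{-m/4}\|\tau\|_\infty^2$. This proves (6), and therefore (5).

**Step 4: the operator $\mathcal R$.** Let $\mathcal P=\mathcal A^*\mathcal A=\mathcal A\mathcal A^*$, so that $0\le\mathcal P\le I$. Set
$$\mathcal R=\big(I-(I-\mathcal P)^J\big)^L\mathcal A^*.$$
By the spectral theorem, $\|\mathcal R\|\le1$ and
$$\|\mathcal A^*-\mathcal R\|\le\sup_{0\le t\le1}L(1-t)^J\sqrt t\le LJ^{-1/2}\le\delta^2.$$
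If $\|\xi\|_\infty\le1$, then $\mathcal R\xi=(\mathcal A^*)^L\tau$, where
$$\tau=\mathcal A^L\Big(\sum_{j=0}^{J-1}(I-\mathcal P)^j\Big)^L\mathcal A^*\xi,\qquad\|\tau\|_2\le J^L,\qquad\|\tau\|_\infty\le2^{JL}.$$
Since $\ell\ge J$ and $m^{1/4}\ge J^3$, inequality (5) gives
$$\Big|\int e_d|\mathcal R\xi|^2\Big|\le2J^{-3L}J^{2L}4^L=2(4/J)^L\le N^{-11}.$$
Polarization gives (4). ∎

## 3. A Bessel-type inequality

For vectors, $|\cdot|$ is the Euclidean norm. For matrices it is the Hilbert–Schmidt norm. The $L^q$ norms are formed from these.

**Lemma 4.** *Let $\mu$ be diffuse and $r\le N$. Let $g=(g_1,\dots,g_r)$ consist of trigonometric polynomials with pairwise disjoint sets of frequencies, with at most $N$ frequencies in total and $\|g\|_2\le1$. Let $\omega:\mathbb T\to\mathbb C^r$ satisfy $\|\omega\|_2\le1$ and $\|\omega\|_\infty\le N$. Then*
$$\sum_h\mu(h)\int_{\mathbb T}\Big|\sum_bg_b(hx)\omega_b(x)\Big|\,dx\le\|\omega\|_1^{1/2}\Big(\sum_b\|g_b\|_2^2\|\omega_b\|_2^2\Big)^{1/4}+2\delta.$$

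*Proof.* Lift everything to $X$. Define the matrix function $\Omega_{ab}=\overline{\omega_a}\omega_b/|\omega|$, with $\Omega=0$ where $\omega=0$. Then $|\Omega|=|\omega|$ and $\sum_a|\Omega_{ab}|^2=|\omega_b|^2$. Applying operators entrywise, put
$$\sigma=\mathcal A^*|\omega|,\qquad W=\mathcal A^*\Omega,\qquad W'=\mathcal R\Omega.$$
By Lemma 3, $\|W-W'\|_2\le\delta^2$.

Apply $U_h^{-1}$ inside the $h$-th integral, and then use Cauchy–Schwarz in $h$. The quantity to be estimated equals
$$\int\sum_h\mu(h)\,(U_h^{-1}|\omega|)^{1/2}\big(g^*(U_h^{-1}\Omega)g\big)^{1/2}\le\int\sigma^{1/2}(g^*Wg)^{1/2}.$$
We have $g^*Wg\le|g||W'g|+|g|^2|W-W'|$. By Hölder's inequality, the last integral is at most
$$\|\sigma\|_1^{1/2}\|g\|_2^{1/2}\|W'g\|_2^{1/2}+\|\sigma\|_2^{1/2}\|g\|_2\|W-W'\|_2^{1/2}\le\|\omega\|_1^{1/2}\|W'g\|_2^{1/2}+\delta.$$

Each frequency $n$ occurs in just one component $g_{b(n)}$, say with coefficient $c_n$. Hence
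$$\|W'g\|_2^2=\sum_{a=1}^r\sum_{n,n'}c_n\overline{c_{n'}}\int e_{n-n'}W'_{a,b(n)}\overline{W'_{a,b(n')}}.$$
Since $\|\mathcal R\|\le1$, the terms with $n=n'$ contribute at most $\sum_b\|g_b\|_2^2\|\omega_b\|_2^2$. By (4), the other terms contribute at most $r(\sum|c_n|)^2N^{-10}N^2\le N^{-6}$. The lemma follows, since $N^{-3/2}\le\delta$. ∎

**Corollary 5.** *Let $\mu$ be diffuse and put $\Phi_B(x)=\sum_h\mu(h)|f_B(hx)|$. Let $B_i\subset\mathbb Z$ be nonempty sets with $\sum_i|B_i|\le M\le N$ and $|B_i|\le\beta M$. Then $\Phi=\max_i\Phi_{B_i}$ satisfies, for all $\lambda>0$,*
$$\mathbb P(\Phi>\lambda\sqrt M)\ll\beta\lambda^{-4}+\delta^2\lambda^{-2},\qquad\|\Phi\|_2\ll(\beta^{1/4}+\delta)\sqrt M.$$

*Proof.* Fix $B=B_i$ and $s>0$. Let $\Psi=\Phi_B/|B|^{1/2}$ and $y=\|\Psi1_{\Psi>s}\|_2$. We claim that $y\le1/s+4\delta$.

We may assume $y>\delta$. Then $\omega=\Psi1_{\Psi>s}/y$ satisfies $\|\omega\|_2=1$, $\|\omega\|_\infty\le\sqrt N/\delta\le N$ and $\|\omega\|_1\le y/s$. Lemma 4 with $r=1$ gives
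$$y=\int\Psi\omega\le(y/s)^{1/2}+2\delta\le\frac y2+\frac1{2s}+2\delta,$$
which proves the claim.

Taking $s=\lambda(M/|B_i|)^{1/2}$ and summing over $i$, we obtain
$$\int\Phi^21_{\Phi>\lambda\sqrt M}\ll\sum_i\Big(\frac{|B_i|^2}{\lambda^2M}+\delta^2|B_i|\Big)\le(\beta\lambda^{-2}+\delta^2)M.$$
This gives the first assertion. For the second, take $\lambda=\beta^{1/4}$. ∎

## 4. Predictable endpoints

In this section and the next, fix a power of two $H\le N/2$. Call a prime $p$ **admissible** if $z<p\le H/z$. Let $\mathcal H$ be the set of integers in $(H,2H]$ that have an admissible prime factor, and assume it is nonempty. Fix complex numbers $w_h$ with $|w_h|\le1$, and put
$$G_B(x,a)=\frac1H\sum_{h\in\mathcal H}w_hf_B(hx)e(-ha).$$
For a function $F(x,a)$, write $\|F\|_*=\|\sup_a|F(\cdot,a)|\|_2$. Trivially $\|G_B\|_*\le|B|^{1/2}$.

Let $r$ be $1$ or an admissible prime, and let $c$ be coprime to $r$. Then
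$$\mu_{r,c}=\frac r{2H}1_{\mathcal H\cap(c+r\mathbb Z)}\quad\text{is diffuse.}\tag{8}$$
Indeed, its mass is at most $\frac r{2H}(\frac Hr+1)\le1$. If $h$ is in its support and divides $T\ne0$, then $h$ is a multiple of a prime $q>z$ with $q\mid T$ and $q\nmid r$. There are at most $\log|T|$ such primes. Each accounts for at most $H/(rq)+1\le2H/(rz)$ values of $h$.

The next lemma is the conditional variance estimate.

**Lemma 6.** *Let $p$ be admissible, $j\ge0$ and $|B|\le N$. Let $\alpha:\mathbb T\to\mathbb T$ be measurable.*

*(i) Suppose that no element of $B$ is divisible by $p^j$, and that $\alpha$ has period $p^{-j}$. Then*
$$\|G_B(x,\alpha(x))\|_2\ll\delta|B|^{1/2}.$$

*(ii) Suppose that $B\subset p^j\mathbb Z$, that each residue class modulo $p^{j+1}$ contains at most $\beta|B|$ elements of $B$, and that $p\alpha$ has period $p^{-j-1}$. Then*
$$\|G_B(x,\alpha(x))\|_2\ll(\beta^{1/4}+\delta)|B|^{1/2}.$$

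*Proof.* The terms with $p\mid h$ contribute at most $(2/p)|B|^{1/2}\le\delta|B|^{1/2}$. So we may assume that $w_h=0$ whenever $p\mid h$.

We first make a computation common to both parts. Let $C\subset p^i\mathbb Z$ with $1\le|C|\le N$, and let $Q=p^{i+1}$. Suppose that $\alpha=\alpha_0+s/p$, where $\alpha_0$ has period $1/Q$ and $s$ is an integer-valued measurable function. Put
$$y=|C|^{-1/2}\|G_C(x,\alpha(x))\|_2,$$
and assume $y>\delta$, since otherwise the bounds we need are immediate. The function
$$\omega(x)=\overline{G_C(x,\alpha(x))}/(y|C|^{1/2})$$
satisfies $\|\omega\|_2=1$ and $\|\omega\|_\infty\le N$.

For $0\le b<p$, let $g_b$ be the part of $|C|^{-1/2}f_C$ with frequencies congruent to $bp^i$ modulo $Q$. For $1\le c<p$, let $\omega^c_b$ be the part of the Fourier series of $\omega\,e(-cs/p)$ with frequencies congruent to $-cbp^i$ modulo $Q$. Parseval's identity on $\mathbb Z/Q\mathbb Z$ gives
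$$\sum_b|\omega_b^c(x)|^2\le\frac1Q\sum_{t=0}^{Q-1}|\omega(x+t/Q)|^2.$$
So for each $c$, the vector $(\omega_b^c)_b$ satisfies the hypotheses of Lemma 4.

If $h\equiv c\pmod p$, then all frequencies of $e(-h\alpha_0(x))g_b(hx)$ are congruent to $cbp^i$ modulo $Q$. Therefore
$$y=|C|^{-1/2}\int G_C(x,\alpha(x))\omega(x)\,dx=\frac1H\sum_{c=1}^{p-1}\sum_{\substack{h\in\mathcal H\\h\equiv c\ (p)}}w_h\int e(-h\alpha_0(x))\sum_bg_b(hx)\omega_b^c(x)\,dx.$$
By (8), Lemma 4 and concavity,
$$y\le2\Big(\frac1p\sum_{c=1}^{p-1}V_c\Big)^{1/4}+4\delta,\qquad\text{where }V_c=\sum_b\|g_b\|_2^2\|\omega_b^c\|_2^2.\tag{9}$$

For (ii), take $C=B$, $i=j$ and $\alpha_0=\{p\alpha\}/p$. Then $V_c\le\beta$ for every $c$, and (9) gives the result.

For (i), let $B_i$ be the set of elements of $B$ of $p$-adic valuation exactly $i$, for $0\le i<j$. The function $\alpha$ has period $p^{-i-1}$, so we may take $C=B_i$ and $s=0$. Here $g_0=0$. For fixed $b\ne0$, the functions $\omega_b^c$ with $1\le c<p$ are projections of $\omega$ onto distinct residue classes. Hence $\sum_cV_c\le1$. Since $p^{-1/4}\le\delta$, inequality (9) gives
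$$\|G_{B_i}(x,\alpha(x))\|_2\ll\delta|B_i|^{1/2}.$$
Finally, every frequency of $G_{B_i}(x,\alpha(x))$ lies in some $hn+p^j\mathbb Z$ with $p\nmid h$ and $n\in B_i$, so it has valuation exactly $i$. These functions are therefore orthogonal for different $i$, and (i) follows. ∎

The next lemma passes from predictable endpoints to a supremum over all endpoints.

**Lemma 7.** *Let $1\le r\le H$ and $Q\ge1$ be integers, and let $|B|,|B'|\le M$ with $rB'\subset Q\mathbb Z$. Let*
$$F(x,a)=\frac rH\sum_{\substack{H<h\le2H\\r\mid h}}w_h'f_{B'}(hx)e(-ha),\qquad|w_h'|\le1.$$
*Suppose that $\kappa>0$, and that $\|G_B(x,\alpha(x))\|_2\le\kappa\sqrt M$ for every measurable $\alpha$ such that $r\alpha$ has period $1/Q$. Then*
$$\big\|\min(|F|,|G_B|)\big\|_*\ll\kappa^{2/5}\sqrt M.$$

*Proof.* Put $K=\kappa^{-2/5}$. By the trivial bound we may assume $K\ge2$. Define
$$V(x)=\Big(\frac rH\sum_{\substack{H<h\le2H\\r\mid h}}|f_{B'}(hx)|^2\Big)^{1/2},\qquad V_0(x)=\frac1H\sum_{H<h\le2H}|f_B(hx)|.$$
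Both have $L^2$ norm $O(\sqrt M)$. We also have $|\partial_aF|\ll HV$ and $|\partial_aG_B|\ll HV_0$.

Write $F(x,a)=\widetilde F(x,ra)$. Let $K'=\lceil KH/r\rceil$, and let $\Gamma\subset\mathbb T$ be the subgroup of order $K'$. The integers $h/r$ occurring in $\widetilde F$ are distinct modulo $K'$. So Parseval's identity gives
$$\sum_{\theta\in\Gamma}|\widetilde F(x,\theta)|^2\le\frac{K'r}HV(x)^2\le2KV(x)^2.$$
Hence at most $2K^3$ points $\theta\in\Gamma$ satisfy $|\widetilde F(x,\theta)|>V(x)/K$. List them in increasing order as $\theta_i(x)$, $1\le i\le 2K^3$, padding the list with zeros. Since $\widetilde F$ and $V$ have period $1/Q$ in $x$, each $\theta_i$ is measurable and has period $1/Q$.

Among the $r$ solutions $a\in[0,1)$ of $ra\equiv\theta_i(x)\pmod 1$, let $\alpha_i(x)$ be the least one that maximizes $|G_B(x,a)|$. The hypothesis applies to each $\alpha_i$.

Every $a$ is within $1/(KH)$ of some $a'$ with $ra'\in\Gamma$. Either $|F(x,a')|\le V(x)/K$, or $ra'$ is on the list. Thus
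$$\sup_a\min(|F(x,a)|,|G_B(x,a)|)\ll\frac{V(x)+V_0(x)}K+\max_i|G_B(x,\alpha_i(x))|.$$
The right side has $L^2$ norm $O\big((K^{-1}+K^{3/2}\kappa)\sqrt M\big)=O(\kappa^{2/5}\sqrt M)$. ∎

Translating both $B$ and $B'$ by an integer $n_0$ replaces $a$ by $a-n_0x$ in both $F$ and $G_B$. So the norm in the conclusion of Lemma 7 is unchanged by such a translation.

## 5. Arbitrary sets and arbitrary endpoints

**Proposition 8.** *If $A\subset\mathbb Z$ and $N^{1/4}\le|A|\le N$, then $\|G_A\|_*\ll L^{-2}|A|^{1/2}$.*

*Proof.* Put $M=|A|$ and $\eta=L^{-100}$, so that $\eta M>1$. By a *ball* we mean a residue class modulo $p^j$, where $p$ is admissible and $j\ge0$.

Start with the partition $\{A\}$. Whenever a ball cuts a piece into two parts, each of size at least $\eta M$, replace that piece by the two parts. The process ends with pieces $A_1,\dots,A_t$, where $t\le1/\eta$. They have two properties.

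* **(P1)** For any two pieces, some ball contains one and is disjoint from the other.
* **(P2)** A ball containing at least $\eta M$ elements of a piece contains all but fewer than $\eta M$ of its elements.

We have the pointwise inequality
$$|G_A|\le\max_i|G_{A_i}|+\sum_{i<i'}\min(|G_{A_i}|,|G_{A_{i'}}|).\tag{10}$$

**Pairs of pieces.** Take two pieces. By (P1), after a translation one of them, $B'$, lies in $p^j\mathbb Z$, and the other, $B$, is disjoint from $p^j\mathbb Z$. Apply Lemma 6(i), and then Lemma 7 with $r=1$, $Q=p^j$ and $F=G_{B'}$. This gives
$$\|\min(|G_{B'}|,|G_B|)\|_*\ll\delta^{2/5}\sqrt M.$$
So the sum in (10) has norm $O(\eta^{-2}\delta^{2/5}\sqrt M)=O(L^{-40}\sqrt M)$.

**Small pieces.** Consider the pieces with $|A_i|\le\sqrt\eta M$. We have $|G_{A_i}(x,a)|\le2\Phi_{A_i}(x)$, where $\Phi$ is formed with the weight $\mu_{1,1}$ of (8). By Corollary 5, the maximum over these pieces has norm
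$$O\big((\eta^{1/8}+\delta)\sqrt M\big)=O(L^{-2}\sqrt M).$$

**Large pieces.** Let $C$ be a piece with $|C|>\sqrt\eta M$. For $h\in\mathcal H$, let $p(h)$ be its least admissible prime factor. For any set $B$ put
$$F_{p,B}(x,a)=\frac pH\sum_{h\in\mathcal H,\ p(h)=p}w_hf_B(hx)e(-ha).$$
Then $G_C=\sum_pp^{-1}F_{p,C}$, where the sum is over admissible primes. Also $\|F_{p,B}\|_*\le2|B|^{1/2}$.

Fix an admissible $p$. Choose $j\ge0$ maximal such that some class modulo $p^j$ contains at least $\eta M$ elements of $C$. The maximum exists because $\eta M>1$. Let $B$ be the intersection of $C$ with this class.

By (P2), $|C\setminus B|<\eta M\le\sqrt\eta|C|$. By maximality, every class modulo $p^{j+1}$ contains fewer than $\eta M\le2\sqrt\eta|B|$ elements of $B$. Translate $B$ into $p^j\mathbb Z$. Apply Lemma 6(ii), and then Lemma 7 with $r=p$, $Q=p^{j+1}$, $B'=B$ and $\kappa\asymp\eta^{1/8}$, using $|B|$ as the size bound. We obtain
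$$\|\min(|F_{p,B}|,|G_B|)\|_*\ll\eta^{1/20}|B|^{1/2}.$$
Restoring the elements of $C\setminus B$ costs $O(\eta^{1/4}|C|^{1/2})$ by the trivial bounds. Hence
$$\|\min(|F_{p,C}|,|G_C|)\|_*\ll\eta^{1/20}|C|^{1/2}=L^{-5}|C|^{1/2}.$$

Now
$$|G_C|^2\le\sum_p\frac1p|F_{p,C}||G_C|\le\sum_p\frac1p\min(|F_{p,C}|,|G_C|)\,\big(|F_{p,C}|+|G_C|\big).$$
Take the supremum over $a$, integrate in $x$, and use Cauchy–Schwarz. Since $\sum_{p\le N}1/p\ll L$, we get $\|G_C\|_*^2\ll L^{-4}|C|$. Summing over the large pieces shows that their maximum has norm $O(L^{-2}\sqrt M)$.

Inserting the three estimates into (10) completes the proof. ∎

## 6. The upper bounds

*Proof of Theorem 2.* By extending the sequence and adjusting constants, we may assume that $N$ is a large power of $2$. We have
$$1_{[a,b)}(\{t\})-(b-a)=\psi(t-b)-\psi(t-a).$$
So for $|A|\le N$, inequality (3) gives
$$\Delta_A(x)\ll1+\frac1N\sum_{h\le N}|f_A(hx)|+\sup_a\Big|\sum_{h\le N}\frac{\gamma_h}hf_A(hx)e(-ha)\Big|.\tag{11}$$
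We must bound the maximum of this over the initial segments $A=\{n_1,\dots,n_M\}$. By the Carleson–Hunt inequality, the first two terms contribute $O(\sqrt N)$ in $L^2$.

For $0\le i\le\log_2N$, divide $\{n_1,\dots,n_N\}$ into $2^i$ consecutive blocks of size $2^{-i}N$, called the blocks of level $i$. Every initial segment is a disjoint union of blocks, with at most one from each level. We split the harmonics in the last term of (11) into three classes.

**Class 1: $h$ has no prime factor exceeding $z$.** By Mertens' theorem, the sum of $1/h$ over this class is at most $\prod_{p\le z}(1-1/p)^{-1}\ll\log\log N$. By the Carleson–Hunt inequality, this class contributes $O(\sqrt N\log\log N)$ in $L^2$.

**Class 2: $h\in(H,2H]$, with $H$ a power of $2$, and $h$ has a prime factor in $(z,H/z]$.** For each $H$ take $w_h=H\gamma_h/h$. At each level,
$$\big\|\max_B|G_B|\big\|_*\ll L^{-2}\sqrt N,$$
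where $B$ runs over the blocks of that level. For blocks of size at least $N^{1/4}$, this follows by squaring Proposition 8 and summing over the blocks. For smaller blocks it follows from $|G_B|\le|B|$. There are $O(L)$ levels and $O(L)$ values of $H$. So this class contributes $O(\sqrt N)$ in $L^2$.

**Class 3: all other $h$.** Such an $h\in(H,2H]$ has a prime factor $q>\max(z,H/z)$. Thus $h=qk$ with $k<2z$. Put
$$Z=\Big(1+\sum_{q\le N,\ q\text{ prime}}\frac1q\Big)\sum_{k<2z}\frac1k\ll(\log\log N)^2.$$
Let $\mu(h)=1/(Zh)$ on this class and $\mu(h)=0$ elsewhere. Its mass is at most $1$, and
$$\sum_{h\mid T}\mu(h)\le\sum_{\substack{q\mid T,\ q>z\\q\text{ prime}}}\frac1q\le\frac{\log|T|}z.$$
So $\mu$ is diffuse.

Let $\Phi_i$ be the maximum of $\Phi_B$ over the blocks of level $i$. Class 3 contributes at most $Z\sum_i\Phi_i$ pointwise. Corollary 5 with $\beta=2^{-i}$ gives $\|\sum_i\Phi_i\|_2\ll\sqrt N$. This proves the $L^2$ assertion of the theorem.

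Corollary 5 also gives, for $s>0$,
$$\mathbb P\Big(\sum_i\Phi_i>2s\sqrt N\Big)\le\sum_i\mathbb P\Big(\Phi_i>\frac{s\sqrt N}{(i+1)^2}\Big)\ll s^{-4}+\delta^2L^5s^{-2}.$$
Take $s$ to be a small constant times $\lambda/Z$. The right side is then $O(Z^4\lambda^{-4}+\lambda^{-2})$. Chebyshev's inequality for all the other contributions completes the proof. ∎

*Proof of Theorem 1(a).* By monotonicity, (2) converges if and only if
$$\sum_{j\ge2}\frac{(\log j)^2}{\phi(2^j)^2}<\infty.$$
In that case, monotonicity also gives $\phi(2^j)^2\gg_\phi j$. Fix $\varepsilon>0$, and apply Theorem 2 with $N=2^{j+1}$ and $\lambda=\varepsilon\phi(2^j)$. The resulting probabilities are $O_{\varepsilon,\phi}((\log j)^2\phi(2^j)^{-2})$, which is summable. By the Borel–Cantelli lemma,
$$\limsup_{N\to\infty}\frac{\Delta_N(x)}{\sqrt N\phi(N)}\le\sqrt2\,\varepsilon\quad\text{a.e.}$$
Let $\varepsilon\to0$ along a sequence. ∎

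## 7. The lower bound

**Lemma 9.** *There is an absolute constant $c>0$ with the following property. For all large $N$ and all $1\le\lambda\le N^{1/4}$, there is a set $A$ of at most $N$ positive integers such that*
$$\mathbb P\Big(\Big|\sum_{n\in A}\psi(nx)\Big|>c\lambda\sqrt N\log\log N\Big)\ge c\lambda^{-2}.$$

*Proof.* Put $\Lambda=\log\log N$. Let $P$ be the product of the primes up to $\sqrt{\log N}$, and let $r$ be their number.

Let $\mathcal G$ be the set of divisors of $2^sP^r$. Its size is $(r+s+1)(r+1)^{r-1}$. Since $(r+1)^r=N^{o(1)}$, we can choose $s\ge0$ so that
$$\frac{\sqrt N}{2\lambda}\le|\mathcal G|\le\frac{\sqrt N}\lambda.$$
Let $\mathcal G'$ be the set of multiples of $P$ in $\mathcal G$. Then $|\mathcal G'|\ge(\frac r{r+1})^r|\mathcal G|\ge|\mathcal G|/3$. By Mertens' theorem,
$$\sum_{h\mid k}\frac1h\ge\prod_{p\mid P}\Big(1+\frac1p\Big)\gg\Lambda\qquad(k\in\mathcal G').\tag{12}$$

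Put $R=\lfloor(\lambda\sqrt N)^{1/3}\rfloor$ and $\rho=|\mathcal G|/R^3\asymp\lambda^{-2}$. We first work on $\mathbb T^4$, with
$$S(x_0,x_1,x_2,x_3)=\sum_{1\le j_1,j_2,j_3\le R}\ \sum_{g\in\mathcal G}\psi\big(g(x_0+j_1x_1+j_2x_2+j_3x_3)\big).$$
This sum has $|\mathcal G|R^3\le N$ terms.

**The variance.** The inner sums for different triples $(j_1,j_2,j_3)$ have disjoint sets of frequencies. By Parseval's identity, $\int\psi(gt)\psi(g't)\,dt=\gcd(g,g')^2/(12gg')$. Hence
$$\int S^2\le R^3|\mathcal G|\prod_{p\mid P}\Big(1+\frac2{p-1}\Big)\ll R^3|\mathcal G|\Lambda^2=\rho R^6\Lambda^2.\tag{13}$$

**A small set where the conditional variance is large.** For $k\in\mathcal G'$ let
$$E_k=\{(x_1,x_2,x_3)\in\mathbb T^3:\operatorname{dist}(kx_i,\mathbb Z)\le1/(10R)\text{ for }i=1,2,3\},$$
and let $E=\bigcup_{k\in\mathcal G'}E_k$. Each $E_k$ has measure $(5R)^{-3}$.

Suppose $k/k'=a/b$ in lowest terms, with $a\le b$. For $t$ uniform on $\mathbb T$, the conditional distribution of $at$ given $bt$ is uniform on a coset of $\frac1b\mathbb Z/\mathbb Z$. It gives mass at most $1/(5R)+1/b$ to an arc of length $1/(5R)$. By symmetry, in all cases
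$$\mathbb P(E_k\cap E_{k'})\ll R^{-3}\big(R^{-3}+\max(a,b)^{-3}\big).$$
Since $\sum_{a,b\ge1}\max(a,b)^{-3}<\infty$, we get $\sum_{k,k'}\mathbb P(E_k\cap E_{k'})\ll\rho^2+\rho\ll\rho$. Also $\sum_k\mathbb P(E_k)\gg\rho$. By Cauchy–Schwarz, $\mathbb P(E)\gg\rho$.

The Fourier series of $\psi$ is $-\sum_{h\ne0}e(ht)/(2\pi ih)$, and $\mathcal G$ contains all divisors of each of its elements. So for $k\in\mathcal G'$, the $k$-th Fourier coefficient of $S$ in the variable $x_0$ has absolute value
$$\frac1{2\pi}\Big(\sum_{h\mid k}\frac1h\Big)\prod_{i=1}^3\Big|\sum_{j=1}^Re(kjx_i)\Big|.$$
On $E_k$, each of the three exponential sums has real part at least $R/2$. By (12), there is an absolute $c_1>0$ such that
$$\int_{\mathbb T}|S|\,dx_0\ge2c_1R^3\Lambda\qquad\text{whenever }(x_1,x_2,x_3)\in E.$$
Let $\mathcal E=\{|S|>c_1R^3\Lambda\}\subset\mathbb T^4$. Then $\int_{\mathcal E}|S|\ge c_1R^3\Lambda\,\mathbb P(E)$. By Cauchy–Schwarz and (13),
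$$\mathbb P(\mathcal E)\gg\frac{R^6\Lambda^2\rho^2}{\rho R^6\Lambda^2}=\rho.$$

**Passing to one variable.** As the integer $D$ tends to infinity, the distribution of $(x,Dx,D^2x,D^3x)$ converges weakly to Haar measure on $\mathbb T^4$. Indeed, each nontrivial Fourier coefficient is eventually zero. The function $S$ is continuous outside a null set. So for large $D$,
$$\mathbb P\big(|S(x,Dx,D^2x,D^3x)|>c_1R^3\Lambda\big)\ge\tfrac12\mathbb P(\mathcal E).$$
For large $D$, the integers $g(1+j_1D+j_2D^2+j_3D^3)$ are also distinct. Let $A$ be the set of these integers. Since $R^3\asymp\lambda\sqrt N$, the lemma follows. ∎

*Proof of Theorem 1(b).* Divergence of (2) gives $\sum_{j\ge2}(\log j)^2\phi(2^{j+1})^{-2}=\infty$. Choose $K_j\to\infty$ so slowly that
$$\lambda_j=\max\Big(1,\frac{K_j\phi(2^{j+1})}{\log j}\Big)\quad\text{satisfies}\quad\sum_j\lambda_j^{-2}=\infty.$$
Let $\mathcal J$ be the set of sufficiently large $j$ with $\lambda_j\le2^{j/4}$. The other indices contribute a finite amount, so $\sum_{j\in\mathcal J}\lambda_j^{-2}=\infty$.

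For $j\in\mathcal J$, apply Lemma 9 with $N=2^j$ and $\lambda=\lambda_j$. Let $A_j$ be the resulting set, and let $Y_j\subset\mathbb T$ be the event in the lemma. For all other $j\ge0$, put $A_j=Y_j=\emptyset$. Enlarge $A_j$ to a set $A_j'$ of exactly $2^j$ positive integers by adjoining larger integers.

Set $n_1=1$, and let $(n_k)_{2^j<k\le2^{j+1}}$ list $m_jA_j'$ in increasing order. Put $Y_j'=\{x:m_jx\in Y_j\}$. We choose the integers $m_j$ successively, so large that $(n_k)$ is increasing and
$$\mathbb P(Y_j'\cap F)\ge\tfrac12\mathbb P(Y_j)\mathbb P(F)$$
for every $F$ in the finite algebra generated by $Y_0',\dots,Y_{j-1}'$. This is possible by Fejér's lemma, which states that $\mathbb P(\{x:mx\in Y\}\cap F)\to\mathbb P(Y)\mathbb P(F)$ as $m\to\infty$.

For every $j_0$, the probability that no $Y_j'$ with $j\ge j_0$ occurs is at most $\prod_{j\ge j_0}(1-\frac12\mathbb P(Y_j))=0$. So almost every $x$ lies in infinitely many $Y_j'$. For $x\in Y_j'$,
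$$\Big|\sum_{2^j<k\le2^j+|A_j|}\psi(n_kx)\Big|\gg\lambda_j2^{j/2}\log j\ge K_j2^{j/2}\phi(2^{j+1}).$$
Hence $|\sum_{k\le N}\psi(n_kx)|\gg K_j\sqrt N\phi(N)$ for $N=2^j$ or for $N=2^j+|A_j|$. This proves the assertion about $\psi$. The assertion about $\Delta_N$ follows from Koksma's inequality $|\sum_{k\le N}\psi(n_kx)|\le\Delta_N(x)$. ∎
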